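# Stochastic hard spheres and DSMC converge to the Boltzmann equation at every power-law scaling above Boltzmann–Grad

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $N$ particles that collide with probability of order $\varepsilon^\alpha$ when they pass within distance $\varepsilon$, with $N\varepsilon^{d-1+\alpha}$ fixed. Rezakhanlou (2004) derived the spatially inhomogeneous Boltzmann equation from this model for $\alpha\ge d+1$. We derive it for every $\alpha>0$, with an algebraic rate in total variation, for as long as the equation has a regular solution. The same theorem bounds the error of Bird's direct simulation Monte Carlo method (DSMC) jointly in the cell size, time step and particle number. For hard spheres, DSMC converges at almost first order with a fixed number of particles per cell. The proof uses a coupling that loosely resembles the parent coupling used by Borghi for genetic algorithms.

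## 1. Introduction

### 1.1 The models

Let $d\ge2$ and $\Omega=\mathbb T^d$ or $\mathbb R^d$. For $z=(x,v)\in\Omega\times\mathbb R^d$, put $|z|^2=|v|^2$ in the first case and $|z|^2=|x|^2+|v|^2$ in the second. Let $d\omega$ be the uniform probability on $S^{d-1}$, and set
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .$$
The Boltzmann equation is
$$(\partial_t+v\cdot\nabla_x)f=\iint B(v-v_*,\omega)\,(f'f_*'-ff_*)\,d\omega\,dv_* .\tag{1}$$
We assume that $B(u,\omega)$ depends only on $|u|$ and $u\cdot\omega$, and that $0\le B\le C|u|^\kappa$ for some $\kappa\in[0,1]$. We also assume that $B$ is Hölder continuous, with a constant growing at most polynomially in $|u|$. Hard spheres have $B=\mathrm{const}\cdot(u\cdot\omega)_-$ and $\kappa=1$.

**Hypothesis (H).** The function $f\ge0$ is a continuous mild solution of (1) on $[0,T]$ with $\int f_0=1$, and for some $A,\beta_0>0$,
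$$\sup_{t\le T}f_t(z)+|\nabla_xf_0(z)|\le Ae^{-\beta_0|z|^2}.$$
Neither $A$ nor $T$ needs to be small.

The $N$ particles start independently with law $f_0$. Each pair $\{i,j\}$ collides with parameter in $d\omega$ at rate $N^{-1}B(v_i-v_j,\omega)J(x_i,x_j;d\omega)$. For $0<\varepsilon<1/2$ we consider two kernels.

* **(S) Stochastic spheres.** $J(x,y;\cdot)=\varepsilon^{-d}V(|x-y|/\varepsilon)\,\delta_{(x-y)/|x-y|}$, and $J(x,x;\cdot)=0$. Here $V\ge0$ is Lipschitz on $[0,1]$, vanishes on $(1,\infty)$, and satisfies $\int_{\mathbb R^d}V(|x|)dx=1$.
* **(C) Cells.** $\Omega$ is divided into cubes of side $\varepsilon$, with $1/\varepsilon\in\mathbb N$, and $J(x,y;d\omega)=\varepsilon^{-d}\mathbf 1\{x,y\text{ in the same cube}\}\,d\omega$.

In both cases $\int J(x,y;d\omega)\,dy=d\omega$.

Positions obey $dx_i=v_i\,d\varphi(t)$, where $\varphi$ depends on a time step $\tau\in[0,1]$. We take $\varphi(t)=t$ if $\tau=0$, and $\varphi(t)=\tau\lfloor t/\tau\rfloor$ otherwise. Model (C) with $\tau>0$ is DSMC in its Markovian form [4, 23]: free flight alternates with a Kac collision process in each cell.

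### 1.2 Previous results

For fixed $\varepsilon$, such systems converge to a mollified Boltzmann equation; see Cercignani [8], Wagner [24] and Graham–Méléard [14]. For bounded kernels, Paul, Pulvirenti and Simonella [20] bound the error of the $k$-particle marginal by $Ce^{Ct\Lambda}k^2/N$, where $\Lambda$ is the norm of the collision operator. Here $\Lambda\asymp\varepsilon^{-d}$, so this requires $\varepsilon\gtrsim(\log N)^{-1/d}$. Approximations of the local equation (1) with slowly vanishing cell size appear in [3, 19, 21].

The best result I know for power-law scalings is due to Rezakhanlou [22]. He proves convergence for stochastic hard spheres when $N\varepsilon^{d-1+\alpha}$ has a positive limit and $\alpha\ge d+1$. In that range each particle has at least of order $\sqrt N$ others within its interaction radius. The result has no rate and leaves open the range $0<\alpha<d+1$.

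For DSMC, the joint limit is discussed formally in [7]. Borghi and Pareschi [6] obtain rates for spatially homogeneous Nanbu schemes and point out the lack of such estimates for Bird's method.

At the Boltzmann–Grad scaling $N\varepsilon^{d-1}\asymp1$, equation (1) was derived from Newtonian hard spheres by Lanford [16] for short times. Deng, Hani and Ma [10] extended this to the lifespan of a regular solution; see [11] for potentials. Those theorems concern a different dynamics and scaling. Hypothesis (H) is of the same type as the one in [10].

### 1.3 New results

Let $f^N_k(t)$ be the law of the first $k$ particles, and put
$$\lambda=\frac{N\varepsilon^d}{\varepsilon^\kappa+\tau}.$$

**Theorem.** *Assume (H), and consider model (S) or (C). For every $k\ge1$ and $\delta>0$ there is a constant $C$, independent of $N\ge k$, $\varepsilon$ and $\tau$, such that for all $t\le T$ with $\varphi(t)=t$,*
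$$\|f_k^N(t)-f_t^{\otimes k}\|_{TV}\le CN^\delta\big(\varepsilon+\tau+\lambda^{-1}\big).\tag{2}$$
*Moreover, for every Borel function $\psi$ with $|\psi|\le1$,*
$$\Big\|\frac1N\sum_i\psi(z_i(t))-\int\psi f_t\Big\|_{L^2(\mathbb P)}\le CN^\delta\big(\varepsilon+\tau+\lambda^{-1}+N^{-1/2}\big).\tag{3}$$

For the hard-sphere kernel this has two immediate consequences.

**Corollary A.** *Let $\tau=0$ and keep $N\varepsilon^{d-1+\alpha}$ constant, with any $\alpha>0$. Then chaos propagates on $[0,T]$, with total variation error $O(\varepsilon^{\min(1,\alpha)-\delta})$ for every $\delta>0$.*

**Corollary B.** *DSMC with $\tau\le\varepsilon$ and $n_c=N\varepsilon^d$ particles per cell has root-mean-square error at most $CN^\delta(\varepsilon+\varepsilon/n_c+N^{-1/2})$. For fixed $n_c$ this is $O(\varepsilon^{1-\delta'})$ for every $\delta'>0$. The method converges even if $n_c=\varepsilon^{1-\alpha}\to0$ with $0<\alpha<1$.*

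This settles the whole range $\alpha>0$ for regular solutions. The theorem does not cover $\alpha=0$ or solutions that are merely renormalized, so it does not replace [22] for rough solutions.

### 1.4 The idea

In Borghi's analysis of genetic algorithms [5], a parent is drawn from the population with probability proportional to a fitness. It is coupled, at small truncated transport cost, to a parent drawn from the reweighted limit law independently of the population. Related couplings appear in [9, 12].

Here the analogue of the fitness is the rate of collision with a given straight trajectory. It varies on the scale $\varepsilon$, and our coupling acts on the *population*. We prescribe the whole genealogy of the selected particle, and show that the resulting population differs from an independent one in only a few trajectory segments (Lemma 4).

The dual form of this coupling is a selection inequality (Proposition 5). Iterating it shows that the integrated collision rate is concentrated along all straight trajectories simultaneously. That concentration is what keeps the coupling cheap, so the argument closes on all of $[0,T]$.

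We also use the following known ideas:

* Wild sums and backward clusters [1, 14, 25];
* concentration from bounded size-bias couplings [2, 13];
* lower bounds combined with conservation of mass, as in [15, 18];
* a one-sided $L^1$ estimate in the spirit of Lions [17].

## 2. Preliminaries

### 2.1 Conventions

Fix $k$ and $\delta\in(0,1)$. We may assume that $N$ is large and that $\varepsilon+\tau+\lambda^{-1}\le N^{-\delta}$, since otherwise the theorem is trivial. Then $\varepsilon^{-d}\le N^2$ and $\lambda\le N$. Set
$$R=(\log N)^{3/4},\quad m=\lfloor\tfrac{\delta}{10}\log_2N\rfloor,\quad K=2^m,\quad\eta=K^{-1},\quad L=8kK^2,\quad\rho=CR^2/\lambda,$$
where the last constant is fixed by Lemma 1(a). Then $e^{CR}=K^{o(1)}$ and $L\rho\le K^{-7}$.

A quantity is *negligible*, written $\mathrm{negl}$, if it is $O(N^{-P})$ for every $P$. All such bounds below are uniform in the times, test functions, events and genealogies involved.

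We describe a particle by its *line* $\xi=(q,v)$. Its state at time $t$ is $\Phi_t\xi=(q+\varphi(t)v,v)$, so lines change only at collisions. Put $F_t(q,v)=f_t(q+tv,v)$, which is a probability density. It suffices to compare the law of the lines with $F_t$. Let $\mu_t$ be their empirical measure.

Until Section 5.2 we work with a cutoff system. For $(x,v)=\Phi_t\xi$ and $(y,v_*)=\Phi_t\zeta$, its pair rate is $N^{-1}\mathcal K_t$, where
$$\mathcal K_t(\xi,\zeta;d\omega)=\mathbf 1\{|\Phi_t\xi|^2+|\Phi_t\zeta|^2\le R^2\}\,B(v-v_*,\omega)J(x,y;d\omega).$$
Let $r_t(\xi,\zeta)=r_t(\zeta,\xi)$ be the total mass of $\mathcal K_t$, and define
$$\nu_t[g](\xi)=\int r_t(\xi,\zeta)\,g(d\zeta),\qquad\nu_t=\nu_t[F_t].$$

Let $Q_t(g,h)$ be the density of the outgoing line $\xi'$ under $g(\xi)h(\zeta)\,d\xi\,d\zeta\,\mathcal K_t(\xi,\zeta;d\omega)$. For fixed $x,y,\omega$, a collision is a measure-preserving involution of the velocities, and it preserves the cutoff. Thus $Q_t(g,h)(\xi)$ is the integral of $g(\xi')h(\zeta')$ against $d\zeta\,\mathcal K_t$, with $B(u,\omega)$ replaced by $B(u,-\omega)$.

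Finally, let $M(\xi)=e^{-\beta|\xi|^2}$ with a small fixed $\beta>0$, let $\|g\|=\sup|g|/M$, and put
$$\bar r_t(\xi,\zeta)=C\varepsilon^{-d}(|v-v_*|+\varepsilon)^\kappa\,\mathbf 1\{|x-y|\le2d\varepsilon,\ |v|\le 2R,\ |v_*|\le2R\}.$$

### 2.2 Kernel estimates

**Lemma 1.**

(a) *We have $r\le\bar r\le N^3$, and*
$$\frac1N\int_0^T\bar r_t(\xi,\zeta)\,dt\le\rho,\qquad\int\bar r_t(\xi,\zeta)M(\zeta)\,d\zeta\le C_1R.$$

(b) *Every allowed collision satisfies $M(\xi')M(\zeta')\le CM(\xi)M(\zeta)$. Hence $\|Q_t(g,h)\|\le CR\|g\|\|h\|$.*

(c) *We have $\|F_t\|\le C$ and $\|\partial_tF_t-Q_t(F_t,F_t)+\nu_tF_t\|\le CR(\varepsilon+\tau)$.*

(d) *There is a family $\mathcal F$ of at most $N^C$ Borel functions $\chi_t(\zeta)$, each satisfying $0\le\chi\le\bar r(\xi_0,\cdot)$ for some $\xi_0$, with the following property. For every $\xi$ there are $\chi^\pm\in\mathcal F$ such that*
$$\chi^-\le r(\xi,\cdot)\le\chi^+,\qquad\int_0^T\!\!\int(\chi^+-\chi^-)\,d\zeta\,dt\le1/N.$$

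*Proof.* (a) Only the time integral needs an argument, and it is immediate if $u=v-v_*$ satisfies $|u|\le\varepsilon$. Otherwise, the two lines pass within distance $2d\varepsilon$ at most $CR$ times, and each passage lasts at most $C\varepsilon/|u|+\tau$. Hence
$$\int_0^T\bar r_t\,dt\le CR\varepsilon^{-d}|u|^\kappa(\varepsilon/|u|+\tau)\le CR^2\varepsilon^{-d}(\varepsilon^\kappa+\tau).$$

(b) On the torus, $|\xi|^2+|\zeta|^2$ is conserved. On $\mathbb R^d$ it changes by $-2\varphi(t)(x-y)\cdot(v'-v)=O(\varepsilon R)$.

(c) The first bound follows from (H). We next show that, for some $\beta_1>0$,
$$|f_t(x+y,v)-f_t(x,v)|\le C|y|e^{-\beta_1|z|^2}\qquad(|y|\le1,\ t\le T).\tag{4}$$
Let $G_t(q,v)=F_t(q+y,v)-F_t(q,v)$. For small $\beta'>0$, both terms are at most $Ce^{-2\beta'|\xi|^2}$, and $|G_0|\le C|y|e^{-2\beta'|\xi|^2}$. Put
$$w_t=\exp\big(C't-\beta'(2-t/T)|\xi|^2\big),\qquad S=\sup_{t,\xi}|G_t|/w_t<\infty .$$
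The local collisions in (1) conserve $|(x-tv,v)|^2+|(x-tv_*,v_*)|^2$. For $C'$ large, (1) therefore gives
$$|\partial_tG_t|\le CS(1+|v|)w_t\le\tfrac12S\,\partial_tw_t.$$
Thus $S\le C|y|+S/2$, which proves (4).

Now $\partial_tF_t(\xi)$ is the right side of (1) at $(q+tv,v)$. Replace $\omega$ by $-\omega$ in its gain term, and write $d\omega=\int J(x,y;d\omega)dy$. The part excluded by the cutoff is at most $Ce^{-cR^2}M(\xi)\le C\varepsilon M(\xi)$. The remaining part differs from $Q_t(F,F)-\nu_tF$ only in the positions at which $f_t$ is evaluated, and these move by at most $C(\varepsilon+R\tau)$. Applying (4) proves the claim, provided $\beta$ is small enough.

(d) The function $r(\xi,\cdot)$ vanishes unless $|\xi|\le CR$. Divide this region into cubes of side $h=N^{-P}$. In model (C), subdivide further according to the cell containing $q+\varphi(t)v$ at each point of a time grid of mesh $h$. This is a subdivision by polynomially many hyperplanes in dimension $2d$, so it creates polynomially many classes.

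Fix a class and a line $\xi_0$ in it, with position $x_0$ at time $t$. Call $(t,\zeta)$ exceptional in any of these cases:

* $\big||\Phi_t\xi_0|^2+|\Phi_t\zeta|^2-R^2\big|\le CRh$;
* in (S), $|x_0-y|\le\sqrt h$ or $\big||x_0-y|-\varepsilon\big|\le Ch$;
* in (C), $t$ lies in one of the at most $CR/\varepsilon$ grid intervals in which $\xi_0$ changes cell.

Within the support of $\bar r(\xi_0,\cdot)$, the exceptional set has measure at most $N^{C'}h^{c}$. Outside the exceptional set, $r_t(\xi,\zeta)$ varies by at most $N^{C'}h^c$ as $\xi$ ranges over the class. The constants $C'$ and $c>0$ do not depend on $P$.

On the exceptional set take $\chi^-=0$ and $\chi^+=\bar r(\xi_0,\cdot)$. Elsewhere take $r(\xi_0,\cdot)\pm N^{C'}h^c$, clipped to $[0,\bar r(\xi_0,\cdot)]$. For large $P$ these functions, together with the zero function, form the required family. ∎

### 2.3 Wild sums

For $\theta>0$ and a bounded Borel function $\ell_t(\xi)$, consider
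$$\partial_tg=\theta Q_t(g,g)-\ell_tg.\tag{5}$$
By Lemma 1(b) and Picard iteration, a datum $g_0\ge0$ with $\|g_0\|<\infty$ has a unique nonnegative solution, which continues as long as its norm stays bounded. Define
$$W^0_t=e^{-\int_0^t\ell}F_0,\qquad W^j_t=\theta\int_0^te^{-\int_s^t\ell}\sum_{j'+j''=j-1}Q_s(W_s^{j'},W_s^{j''})\,ds,$$
and put $W=\sum_jW^j$ and $W^{\le K}=\sum_{j\le K}W^j$. If $g_0\ge F_0$, induction on the partial sums gives $W\le g$. In that case $W$ solves (5) with datum $F_0$, so $W=g$ when $g_0=F_0$.

Take $\ell_t=\nu_t-a'_t$ for a scalar function $a'$, and let $\theta\le2$. Since $\nu\ge0$, Lemma 1 shows that, as long as $\|g-F\|\le1$,
$$\|g_t-F_t\|\le\|g_0-F_0\|+C_0\int_0^t\Big(R\|g_s-F_s\|+R|\theta-1|+|a'_s|+R(\varepsilon+\tau)\Big)ds.\tag{6}$$
Set
$$C_2=8C_0(3+C_1),\qquad b_t=e^{C_2R(t-T)},\qquad a_t=C_1Rb_t.$$
Note that $\eta+\varepsilon+\tau=o(b_0)$.

**Lemma 2.** *If $\|g_0-F_0\|\le b_0/4$, $|\theta-1|\le b_0$ and $|a'|\le a$, then $g$ exists on $[0,T]$ and $\|g_t-F_t\|\le b_t/2$.*

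*Proof.* As long as $\|g_s-F_s\|\le b_s$ on $[0,t]$, the right side of (6) is at most $b_0/4+b_t/8$. The claim follows by continuity. ∎

Let $\hat g$ be the solution with $\theta=\hat\theta:=1+b_0$, $a'=a$ and $\hat g_0=F_0+b_0M/4$. Lemma 2 and the bound $\nu\le CR$ give
$$e^{-CR}M\le\hat g_t\le F_t+b_tM/2.\tag{7}$$
Comparing Wild sums term by term, we obtain
$$W-W^{\le K}\le\hat\theta^{-K}\hat g\le\mathrm{negl}\cdot M\qquad\text{whenever }\theta\le1\text{ and }\ell\ge\nu.\tag{8}$$

## 3. Genealogies

Fix a time $t$ and *roots* $1,\dots,n$. Go backward from $t$, starting with the set of roots. Whenever a label in the current set collides, record the collision and add its partner to the set.

The resulting *genealogy* $\gamma$ consists of the labels reached, their initial lines, and the recorded collisions (times, pairs and parameters). Let $|\gamma|$ be the number of these collisions. A root is *active* on $[0,t]$. Any other label of $\gamma$ is active from time $0$ until its last recorded collision.

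The genealogy determines the lines of all active labels. These form $2|\gamma|+n$ segments, on each of which the line is constant. Let $\mathrm{out}(\gamma)$ denote the lines of the roots at time $t$, and write
$$\int_\gamma\ell=\sum_i\int_{\{s:\ i\text{ active}\}}\ell_s(\xi_i(s))\,ds.$$

Define a measure $\pi^n_t(d\gamma)$ by summing over the labels and colliding pairs. Each label carries a factor $F_0(\xi_i)d\xi_i$, and each collision carries a factor $N^{-1}\mathcal K_s(\xi_i,\xi_j;d\omega)\,ds$, evaluated at the incoming lines.

Let $\mathbb P^\gamma$ be the law of the following $N$-particle process on $[0,T]$. Active labels follow $\gamma$ and have no other collisions. Labels outside $\gamma$ start independently with law $F_0$. Pairs of inactive labels collide at the usual rates. Put
$$H_\gamma=\frac1N\int_0^t\sum_{\substack{i<j\\ i\text{ or }j\text{ active}}}r_s(\xi_i(s),\xi_j(s))\,ds.$$
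If $\Gamma$ is the genealogy of the actual path $X$, then for every $G\ge0$,
$$\mathbb E\,G(\Gamma,X)=\int\pi^n_t(d\gamma)\;\mathbb E^\gamma\big[e^{-H_\gamma}G(\gamma,X)\big].\tag{9}$$

To see this, recall that the law of a jump process with bounded rates is the product of its initial law, its jump kernels and $\exp(-\int\text{total rate})$. A path has genealogy $\gamma$ exactly when the labels of $\gamma$ have the prescribed initial lines and the collisions involving active labels are those of $\gamma$. The factors involving active labels give $\pi_t^n(d\gamma)e^{-H_\gamma}$. The remaining factors give $\mathbb P^\gamma$.

The integral $\int_\gamma\nu[\mu]$ differs from $H_\gamma$ only through terms in which both labels are active. By Lemma 1(a),
$$0\le\int_\gamma\nu[\mu]-H_\gamma\le(2|\gamma|+n)^2\rho.\tag{10}$$

**Lemma 3.** *Let $\chi\ge0$ be Borel.*

(a) *We have*
$$\int_{|\gamma|\le K}\hat\theta^{|\gamma|}e^{-\int_\gamma(\nu-a)}\chi(\mathrm{out}\,\gamma)\,\pi^1_t(d\gamma)\le e^\eta\langle\chi,\hat g_t\rangle.$$

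(b) *For $n\le k$, with $W$ the Wild sum associated with $(\theta,\ell)$,*
$$\int_{|\gamma|\le nK}\theta^{|\gamma|}e^{-\int_\gamma\ell}\chi(\mathrm{out}\,\gamma)\,\pi^n_t(d\gamma)\ge(1-CK^2/N)\,\big\langle\chi,(W_t^{\le K})^{\otimes n}\big\rangle.$$

*Proof.* (b) Keep only the genealogies in which every collision adds a new label and each of the resulting $n$ trees has at most $K$ collisions. Such a forest with $j$ collisions has $(N-n)\cdots(N-n-j+1)\ge(1-CK^2/N)N^j$ labellings. Splitting each tree at its last collision gives the recursion that defines the $W^j$.

(a) Here we must also count collisions between two labels that have already been reached. Let $G_{n,j}(t)$ be the image under $\mathrm{out}$ of the measure
$$\mathbf 1\{|\gamma|\le j\}\,\hat\theta^{|\gamma|}e^{-\int_\gamma(\nu-a)}\pi_t^n(d\gamma).$$
We prove by induction on $j$ that
$$G_{n,j}(t)\le(1+K^{-2})^j\,\hat g_t^{\otimes n}\qquad\text{if }n+j\le K+1.$$
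The case $n=1$, $j=K$ gives (a).

Put $U(s,t)=\prod_{i\le n}e^{-\int_s^t(\nu-a)(\xi_i)}$. By (5), $U(s,t)\hat g_s^{\otimes n}\le\hat g_t^{\otimes n}$. In particular the claim holds for $j=0$.

For the induction step, split at the last collision. It involves either a root and a new label, or two roots. By the induction hypothesis, Lemma 1(b) and (7), the measure $(1+K^{-2})^{1-j}G_{n,j}(t)$ has density at most
$$
\begin{aligned}
&U(0,t)\hat g_0^{\otimes n}+\hat\theta\int_0^tU(s,t)\sum_iQ_s(\hat g_s,\hat g_s)(\xi_i)\prod_{l\ne i}\hat g_s(\xi_l)\,ds\\
&\qquad+\frac{e^{CR}}N\sum_{i<l}\int_0^t\bar r_s(\xi_i,\xi_l)\,U(s,t)\hat g_s^{\otimes n}\,ds.
\end{aligned}
$$
The first line equals $\hat g_t^{\otimes n}$, by (5) and the product rule. By Lemma 1(a), the second is at most $e^{CR}K^2\rho\,\hat g_t^{\otimes n}\le K^{-2}\hat g_t^{\otimes n}$. ∎

## 4. The coupling

For an $N$-particle path $X$, define
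$$\Delta_t(X)=\sup_{\xi,\ I\subset[0,t]}\left(\Big|\int_I\big(\nu_s[\mu_s]-\nu_s\big)(\xi)\,ds\Big|-\int_Ia_s\,ds\right),$$
where $I$ ranges over intervals. The function $t\mapsto\Delta_t$ is nondecreasing and $N^3$-Lipschitz, with $\Delta_0=0$. As a supremum of jointly Borel functions, $\Delta_t$ is universally measurable; we complete all filtrations.

For two paths $X$ and $Y$, consider the set $\{(i,s):s\le t,\ \xi_i^X(s)\ne\xi_i^Y(s)\}$. Let $D_t(X,Y)$ be the least number of sets $\{i\}\times I$ needed to cover it, where $I$ is an interval on which both $\xi_i^X$ and $\xi_i^Y$ are constant.

If $0\le\chi\le\bar r(\xi,\cdot)$ for some $\xi$, and $I\subset[0,t]$, then Lemma 1(a) gives
$$\Big|\int_I\langle\chi_s,\mu_s^X-\mu_s^Y\rangle\,ds\Big|\le\rho D_t(X,Y),\qquad|\Delta_t(X)-\Delta_t(Y)|\le\rho D_t(X,Y).\tag{11}$$

**Lemma 4.**

(a) *Let $\gamma$ have at most $k$ roots and at most $kK$ collisions. There is a coupling of $X\sim\mathbb P$ and $Y\sim\mathbb P^\gamma$ such that, outside an event of negligible probability, for all $t\le T$,*
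$$\min\{\Delta_t(X),\Delta_t(Y)\}\le5\eta\quad\Longrightarrow\quad D_t(X,Y)\le L.$$

(b) *Outside an event of negligible probability, $\Delta_t(X)\le5\eta$ implies that every one-root genealogy of $X$ at a time $s\le t$ has fewer than $K$ collisions.*

*Proof.* **Construction.** Initially mark the labels of $\gamma$. Give each unmarked label the same initial line in both systems. Pairs of unmarked labels collide simultaneously in $X$ and $Y$, with the same parameter. All other permitted collisions use independent clocks.

By a *random collision* we mean a collision in either system that is not prescribed by $\gamma$; a simultaneous collision counts once. A label becomes marked when it has a random collision with a marked label. Unmarked labels then always have the same line in both systems, so this construction is a coupling.

Let $\sigma$ be the first time at which $\max\{\Delta_t(X),\Delta_t(Y)\}=1/R$, or $T$ if there is no such time. In both systems,
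$$\int_I\nu_s[\mu_s](\xi)\,ds\le CR|I|+1/R\qquad\text{for all }\xi\text{ and all intervals }I\subset[0,\sigma].\tag{12}$$

**There are no long chains.** A *chain* starts with the first random collision of some label. Each later element is the next random collision of one of the two labels in the preceding element. A chain of length $m$ is specified by a starting label and fewer than $m$ binary choices.

Fix these data, and let $s_1<s_2<\cdots$ be the collision times, with $s_0=0$. Between $s_j$ and $s_{j+1}$, the label being followed has a constant line in $X$. In $Y$ it has no random collisions while active, and a constant line during the rest of this interval. Its intensity is therefore bounded by the sum of two integrands of the form (12).

Apply the compensation formula, and divide the time after $s_j$ into intervals of length $1/m$. This gives
$$\mathbb E\big[e^{-m(s_{j+1}-s_j)}\mathbf 1\{s_{j+1}\le\sigma\}\,\big|\,\text{past at }s_j\big]\le2\sum_{l\ge0}e^{-l}\Big(\frac{CR}m+\frac1R\Big)=o(1).$$
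Hence the probability that some chain of length $m$ is completed by time $\sigma$ is at most $N2^me^{mT}o(1)^m$. This is negligible because $m\asymp\log N$.

**Counting.** Suppose there is no such chain. Up to time $\sigma$, every random collision involving a marked label lies on a chain starting from one of the at most $2kK$ labels of $\gamma$. Each starting label accounts for fewer than $2^m=K$ collisions. Cutting the marked trajectories at these collisions and at the prescribed ones gives
$$D_\sigma(X,Y)\le2kK+2(2kK^2+kK)\le L.$$
If $\sigma<t$, then (11) yields $\min\{\Delta_\sigma(X),\Delta_\sigma(Y)\}\ge1/R-L\rho>5\eta$. So the hypothesis in (a) forces $t\le\sigma$, which proves (a).

For (b), apply the chain estimate to $X$ alone. Each collision has at most two immediate predecessors, so a one-root genealogy with at least $2^m$ collisions contains a chain of length $m$. ∎

The next proposition says that selecting a particle with fitness $\chi$ barely changes the population. No regularity of $\chi$ is required.

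**Proposition 5.** *Let $s\le t\le T$ and $0\le\chi\le N^3$. Let $E$ and $E'$ be events invariant under relabelling. Suppose that $E\subset\{\Delta_t\le4\eta\}$, and that $E'$ contains every path $Y$ with $D_t(X,Y)\le L$ for some $X\in E$. Then*
$$\mathbb E[\langle\chi,\mu_s\rangle;E]\le\langle\chi,F_s+b_sM\rangle\,\mathbb P(E')+\mathrm{negl},\tag{13}$$
$$\mathbb E[\langle\chi,\mu_s\rangle;E']\ge\langle\chi,F_s-b_sM\rangle\,\mathbb P(E)-\mathrm{negl}.\tag{14}$$

*Proof.* By symmetry we may replace $\langle\chi,\mu_s\rangle$ by $\chi(\xi_1(s))$. Let $\gamma$ be a one-root genealogy at time $s$ with $|\gamma|\le K$. On $\{\Delta_t\le5\eta\}$, apply the definition of $\Delta_t$ to each segment of $\gamma$ and use (10). This gives
$$\Big|H_\gamma-\int_\gamma\nu\Big|\le\int_\gamma a+10\eta|\gamma|+6\eta.\tag{15}$$
Lemma 4(a) and (11) give
$$\mathbb P^\gamma(E)\le\mathbb P(E')+\mathrm{negl},\qquad\mathbb P^\gamma(E'\cap\{\Delta_t\le5\eta\})\ge\mathbb P(E)-\mathrm{negl}.$$

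For (13), genealogies with more than $K$ collisions contribute negligibly, by Lemma 4(b). For the others use (9), (15) and Lemma 3(a), noting that $e^{10\eta}\le\hat\theta$. The resulting bound is
$$e^{7\eta}\langle\chi,\hat g_s\rangle\,\mathbb P(E')+\mathrm{negl}.$$
By (7) and $\eta=o(b_0)$, we have $e^{7\eta}\hat g_s\le F_s+b_sM$.

For (14), use (9), (15) and Lemma 3(b) with $\theta=e^{-10\eta}$ and $\ell=\nu+a$. The resulting lower bound is
$$e^{-6\eta}(1-CK^2/N)\langle\chi,W_s^{\le K}\rangle\,\mathbb P(E)-\mathrm{negl}.$$
By Lemma 2 and (8), $e^{-6\eta}(1-CK^2/N)W_s^{\le K}\ge F_s-b_sM$. ∎

## 5. Uniform control of the collision rates

### 5.1 The bootstrap

**Proposition 6.** *The probability $\mathbb P(\Delta_T>2\eta)$ is negligible.*

*Proof.* Take a grid in $[0,T]$ that contains $0$ and $T$, has mesh at most $N^{-5}$, and has $O(N^5)$ points. Fix a grid time $t$, an interval $I\subset[0,t]$ with endpoints in the grid, and $\chi\in\mathcal F$. Put
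$$Z=\int_I\langle\chi_s,\mu_s\rangle\,ds,\qquad Z^\pm=\int_I\langle\chi_s,F_s\pm b_sM\rangle\,ds .$$
By Lemma 1(a), $Z^\pm\le CR$. Let $\iota=K^{-7}$ and $j_*=K^6/2$, so that $L\rho\le\iota$ and $j_*\iota=\eta/2$.

For the upper tail, set
$$E_j=\{Z\ge Z^++\eta-j\iota,\ \ \Delta_t\le3\eta+j\iota\}.$$
By (11), the pair $(E_j,E_{j+1})$ satisfies the hypotheses of Proposition 5 for $j<j_*$. Integrating (13) over $I$ gives
$$(Z^++\eta/2)\,\mathbb P(E_j)\le Z^+\,\mathbb P(E_{j+1})+\mathrm{negl}.$$
Thus $\mathbb P(E_0)\le(1-c\eta/R)^{j_*}+\mathrm{negl}$, which is negligible.

For the lower tail, set
$$E_j=\{Z\le Z^--\eta+j\iota,\ \ \Delta_t\le3\eta+j\iota\}.$$
If $Z^-<\eta$, then $E_0$ is empty. Otherwise (14) gives
$$Z^-\,\mathbb P(E_j)\le(Z^--\eta/2)\,\mathbb P(E_{j+1})+\mathrm{negl},$$
so $\mathbb P(E_0)$ is again negligible.

There are only polynomially many triples $(t,I,\chi)$, and $b_s\langle\chi_s,M\rangle\le a_s$ by Lemma 1(a). Hence, outside one event of negligible probability, $\Delta_t\le3\eta$ implies
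$$\Big|\int_I\langle\chi_s,\mu_s-F_s\rangle\,ds\Big|\le\int_Ia_s\,ds+\eta$$
for all these triples. By Lemma 1(d), passing to an arbitrary function $r(\xi,\cdot)$ and an arbitrary interval in $[0,t]$ costs $O(1/N)\le\eta$. At every grid time, therefore, $\Delta_t\le3\eta$ implies $\Delta_t\le2\eta$.

Finally, $\Delta_0=0$, and $\Delta$ increases by at most $N^{-2}\le\eta$ between consecutive grid times. Induction along the grid gives $\Delta_T\le2\eta$. ∎

### 5.2 Removing the cutoff

Choose $c>0$ so that $|\xi|\le cR$ implies $|\Phi_t\xi|\le R/2$ for all $t\le T$. The original and cutoff systems can be coupled to agree until some line leaves $\{|\xi|\le cR\}$.

Apply (13) with $\chi=\mathbf 1\{|\xi|>cR\}$, $E=\{\Delta_T\le4\eta\}$ and $E'$ the whole space. The integral $\int_{|\xi|>cR}M$ is negligible. By Proposition 6, so is the probability that some line lies outside this set at some grid time.

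The total jump rate of the cutoff system is at most $N^4$. After a first exit, the conditional probability of having no further collision before the next grid time is therefore at least $1/2$. Hence an exit during $[0,T]$ has negligible probability, and it suffices to prove the theorem for the cutoff system.

## 6. The rate of convergence

By Proposition 6, the coupling in Lemma 4(a) satisfies $D_T(X,Y)\le L$ outside an event of negligible probability. We now use this fact to obtain the rate. To treat (2) and (3) together, we allow a weight on paths.

**Proposition 7.** *Let $\Psi$ be a function of the path, invariant under relabelling, with $1\le\Psi\le N$. Suppose that $|\log\Psi(X)-\log\Psi(Y)|\le\vartheta$ whenever $D_T(X,Y)\le L$. Let $p^n_t$ be the law of the first $n$ lines at time $t$ under $\mathbb P^\Psi=\Psi\,\mathbb P/\mathbb E\Psi$. Then for $n\le k$ and $t\le T$,*
$$\|p^n_t-F_t^{\otimes n}\|_{TV}\le e^{CR}(\varepsilon+\tau+\vartheta+K^3\rho).$$

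*Proof.* Put $\vartheta'=\vartheta+K^3\rho$. Fix an $n$-root genealogy $\gamma$ with $|\gamma|\le nK$, and use the coupling of Lemma 4(a), reweighted by $\Psi(X)/\mathbb E\Psi$ where indicated. Since $1\le\Psi\le N$, the event $\mathcal A=\{D_T\le L\}$ still has probability $1-\mathrm{negl}$ after reweighting.

On $\mathcal A$, (10) and (11) give
$$H_\gamma(Y)\le\int_\gamma\nu[\mu^X]+(2kK+k)L\rho.$$
Consequently
$$\frac{\mathbb E^\gamma[e^{-H_\gamma}\Psi]}{\mathbb E\Psi}\ \ge\ e^{-C\vartheta'}\,\mathbb E^\Psi\Big[\mathbf 1_{\mathcal A}\,e^{-\int_\gamma\nu[\mu^X]}\Big]\ \ge\ e^{-C'\vartheta'}\exp\Big(-\int_\gamma\nu[p^1]\Big).$$
The last step is Jensen's inequality, conditionally on $\mathcal A$. It uses the identity $\mathbb E^\Psi\mu_s=p^1_s$. The conditioning costs only a factor $1-\mathrm{negl}$, because $0\le\int_\gamma\nu[\mu^X]\le N^C$.

Let $W$ be the Wild sum with $\theta=1$ and
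$$\ell=\nu+\nu[(p^1-F)_+]\ \ge\ \max\{\nu,\nu[p^1]\}.$$
Since $K^2/N\le C\vartheta'$, formula (9) and Lemma 3(b) give
$$p^n_t\ge(1-C\vartheta')\,(W_t^{\le K})^{\otimes n}.\tag{16}$$

Let $g$ solve (5) with $\theta=1$, loss rate $\nu$ and datum $F_0$. By Lemma 2, (6) and Grönwall's inequality, $\|g_t-F_t\|\le e^{CR}(\varepsilon+\tau)$. Termwise comparison gives $W\le g$, and $W$ solves (5) with loss rate $\ell$. Put $\mathcal D(t)=\int(g_t-W_t)$.

Both $p_t^n$ and $F_t^{\otimes n}$ have mass one. Hence (16) and (8) imply
$$\|p_t^n-F_t^{\otimes n}\|_{TV}=2\int(F_t^{\otimes n}-p_t^n)_+\le C\mathcal D(t)+C\vartheta'+e^{CR}(\varepsilon+\tau).\tag{17}$$

Now subtract the equations for $g$ and $W$, integrate, and discard the nonpositive term $-\int\nu(g-W)$. This gives
$$\mathcal D'(t)\le\iint r_t\,(g\otimes g-W\otimes W)+\int W\,\nu_t[(p^1-F)_+]\le CR\big(\mathcal D(t)+\|p^1_t-F_t\|_{TV}\big).$$
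The second inequality uses $W\le g\le CM$, the symmetry of $r$, and Lemma 1(a). Insert (17) with $n=1$. Since $\mathcal D(0)=0$, Grönwall's inequality gives $\mathcal D(t)\le e^{CR}(\varepsilon+\tau+\vartheta')$. Substituting this into (17) proves the proposition. ∎

**Proof of the Theorem.** Take $\Psi=1$ and $\vartheta=0$. Since $e^{CR}R^2K^3\le N^\delta$, Proposition 7 gives (2).

For (3), put
$$U=\langle\psi\circ\Phi_t,\mu_t-F_t\rangle,\qquad\mathfrak e=CN^\delta(\varepsilon+\tau+\lambda^{-1}+N^{-1/2}).$$
If $D_T(X,Y)\le L$, then $|U(X)-U(Y)|\le2L/N$. Thus $\Psi=1+\sqrt N\,U_+$ is admissible with $\vartheta=2L/\sqrt N$. Applying Proposition 7 with this weight and with the weight $1$ gives
$$\mathbb E[U\Psi]\le\mathfrak e\,\mathbb E\Psi,\qquad|\mathbb EU|\le\mathfrak e .$$
It follows that
$$\mathbb EU_+^2\le\frac{2\mathfrak e}{\sqrt N}+\mathfrak e\,\mathbb EU_+\le2\mathfrak e^2+\mathfrak e\,\|U_+\|_{L^2},$$
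so $\|U_+\|_{L^2}\le2\mathfrak e$. Replacing $\psi$ by $-\psi$ gives the same bound for $U_-$. This proves (3). ∎

## References

1. K. Aoki, M. Pulvirenti, S. Simonella, T. Tsuji, Backward clusters, hierarchy and Wild sums for a hard sphere system in a low-density regime, *Math. Models Methods Appl. Sci.* 25 (2015).
2. R. Arratia, P. Baxendale, Bounded size bias coupling: a Gamma function bound, and universal Dickman-function behavior, *Probab. Theory Related Fields* 162 (2015).
3. H. Babovsky, R. Illner, A convergence proof for Nanbu's simulation method for the full Boltzmann equation, *SIAM J. Numer. Anal.* 26 (1989).
4. G. A. Bird, *Molecular Gas Dynamics and the Direct Simulation of Gas Flows*, Oxford, 1994.
5. G. Borghi, Chaos propagation in genetic algorithms: an optimal transport approach, arXiv preprint (2026).
6. G. Borghi, L. Pareschi, Wasserstein convergence rates for stochastic particle approximation of Boltzmann models, arXiv:2504.10091.
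7. P. Buttà, M. Pulvirenti, S. Simonella, From particle systems to the BGK equation, arXiv:2301.11702.
8. C. Cercignani, The Grad limit for a system of soft spheres, *Comm. Pure Appl. Math.* 36 (1983).
9. R. Cortez, J. Fontbona, Quantitative propagation of chaos for generalized Kac particle systems, *Ann. Appl. Probab.* 26 (2016).
10. Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
11. Y. Deng, N. Jiang, Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.
12. N. Fournier, S. Mischler, Rate of convergence of the Nanbu particle system for hard potentials and Maxwell molecules, *Ann. Probab.* 44 (2016).
13. S. Ghosh, L. Goldstein, Concentration of measures via size-biased couplings, *Probab. Theory Related Fields* 149 (2011).
14. C. Graham, S. Méléard, Stochastic particle approximations for generalized Boltzmann models and convergence estimates, *Ann. Probab.* 25 (1997).
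15. G. Gallavotti, Rigorous theory of the Boltzmann equation in the Lorentz gas, Nota interna 358, Università di Roma (1972).
16. O. E. Lanford, Time evolution of large classical systems, *Lecture Notes in Physics* 38 (1975).
17. P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications II, *J. Math. Kyoto Univ.* 34 (1994).
18. K. Matthies, F. Theil, Validity and failure of the Boltzmann approximation of kinetic annihilation, *J. Nonlinear Sci.* 20 (2010).
19. S. Méléard, Stochastic approximations of the solution of a full Boltzmann equation with small initial data, *ESAIM Probab. Stat.* 2 (1998).
20. T. Paul, M. Pulvirenti, S. Simonella, On the size of chaos in the mean field dynamics, arXiv:1708.07701.
21. M. Pulvirenti, W. Wagner, M. B. Zavelani Rossi, Convergence of particle schemes for the Boltzmann equation, *European J. Mech. B Fluids* 13 (1994).
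22. F. Rezakhanlou, Boltzmann–Grad limits for stochastic hard sphere models, *Comm. Math. Phys.* 248 (2004).
23. S. Rjasanow, W. Wagner, *Stochastic Numerics for the Boltzmann Equation*, Springer, 2005.
24. W. Wagner, A convergence proof for Bird's direct simulation Monte Carlo method for the Boltzmann equation, *J. Stat. Phys.* 66 (1992).
25. E. Wild, On Boltzmann's equation in the kinetic theory of gases, *Proc. Cambridge Philos. Soc.* 47 (1951).
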